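\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{claim}[lemma]{Claim}

\newcommand{\B}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\epsilon}
\newcommand{\half}{\frac12}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\adv}{\operatorname{adv}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\Con}{\mathsf{Con}}
\newcommand{\Red}{\mathsf{Red}}
\newcommand{\Dec}{\mathsf{Dec}}
\newcommand{\XOR}{\mathsf{XOR}}
\newcommand{\Out}{\mathsf{Out}}
\newcommand{\In}{\mathsf{In}}
\newcommand{\IW}{\mathsf{IW}}
\newcommand{\Code}{\mathcal{C}}

\title{Extreme High-End PRGs from Deterministic Hardness Alone}
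\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A pseudorandom generator (PRG) for circuits of size $m$ is \emph{extreme high-end} if its seed has length $(1+o(1))\log m$ and all its outputs can be listed in time $m^{2+o(1)}$. Such a PRG derandomizes algorithms with nearly quadratic slowdown. Existing constructions need either hardness against nondeterministic circuits or one-way functions. Shaltiel and Viola (ITCS 2022) asked whether it suffices to have a function on $\ell$ bits that is computable in time $2^{(1+o(1))\ell}$ and requires ordinary circuits of size $2^{(1-o(1))\ell}$. They gave a partial negative answer, by showing barriers to the known approaches.

\begin{itemize}
\item We answer the question in full, and the answer is positive. The proof is black-box, and its reduction makes only $m^{o(1)}$ queries to the distinguisher. The main step shows that any test which distinguishes random sparse parities of a table from uniform bits can be used to compress the table, with no hybrid argument over the parities.

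\item We strengthen the lower bound of Shaltiel and Viola for black-box hardness amplification to $\half+\eps$ with $a\le 2^\ell/10$ bits of advice. Their bound on the number of queries is $\Omega(1/\eps+\log(2^\ell/a))$. We prove $\Omega(\log(2^\ell/a)/\eps^2)$.
\end{itemize}
\end{abstract}

\section{Introduction}

\subsection{Background}

Nisan and Wigderson \cite{NW} and Impagliazzo and Wigderson \cite{IW} showed how to turn a hard function into a pseudorandom generator. Their transformation loses a polynomial factor in the hardness. This is harmless for proving BPP=P, but it makes the deterministic simulation slow. This paper removes the loss for functions whose hardness is close to the maximum.

For a test $D$ and distributions $X,Y$, let $\adv_D(X,Y)=|\Pr[D(X)=1]-\Pr[D(Y)=1]|$. We write $U_n$ for the uniform distribution on $\B^n$, or $U$ when the length is clear.

\begin{definition}[Extreme high-end PRGs \cite{SV22}]
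A map $G:\B^r\to\B^m$ is an \textsf{$\eps$-PRG} if $\adv_D(G(U_r),U_m)\le\eps$ for all circuits $D$ of size $m$. A family of $\frac1{10}$-PRGs is \textsf{extreme high-end} if $r=(1+o(1))\log m$ and the list of all $2^r$ outputs is computable in time $m^{2+o(1)}$.
\end{definition}

Given such a family, a randomized algorithm with running time $m$ has a deterministic simulation with running time $m^{2+o(1)}$. The main open problem of Shaltiel and Viola \cite{SV22} is to construct such a family from the following assumption.

\begin{description}
\item[\textsc{The extreme high-end hardness assumption}:] There are functions $f_\ell:\B^\ell\to\B$, computable in time $2^{(1+o(1))\ell}$, such that for all large $\ell$ no circuit of size $2^{(1-o(1))\ell}$ computes $f_\ell$.
\end{description}

Throughout, the $o(1)$ terms in assumptions and constructions are taken to be efficiently computable.

\paragraph{Previous constructions.}
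Doron, Moshkovitz, Oh and Zuckerman \cite{DMOZ22} obtained nearly quadratic derandomization from hardness against circuits that use both nondeterminism and randomness. Chen and Tell \cite{CT} use hardness against deterministic circuits, together with one-way functions. Dikstein, Hopkins, Impagliazzo and Pitassi \cite{DHIP} improved the latter construction so that each individual output takes nearly linear time, again assuming one-way functions.

\paragraph{The hybrid argument.}
The standard analysis of a PRG replaces the output bits by uniform bits one at a time. It therefore needs a function that is hard to compute with probability $\half+O(1/m)$. As explained in \cite{SV22}, this route cannot give a seed shorter than about $3\log m$. The loss has been avoided for restricted classes of tests. Fefferman, Shaltiel, Umans and Viola \cite{FSUV} do so using resamplable functions, and a recent paper of Doron et al.\ \cite{DMOZ26} does so for ``insensitive'' algorithms. We know of no earlier result that avoids it for general circuits using only deterministic worst-case hardness.

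\subsection{Black-box proofs}

We use the model of \cite{SV22}. An oracle procedure $\Red$ with advice length $a$ \textsf{recovers} a function $f$ from an oracle $D$ if there is an $\alpha\in\B^a$ such that $\Red^D(z,\alpha)=f(z)$ for all $z$.

\begin{definition}[Black-box proofs]
A \textsf{black-box $\eps$-PRG proof} is a pair $(\Con,\Red)$. The construction assigns to each $f:\B^\ell\to\B$ a map $\Con_f:\B^r\to\B^m$. The reduction $\Red$ must recover $f$ from every $D$ with $\adv_D(\Con_f(U_r),U_m)>\eps$.

In a \textsf{black-box $(\half+\eps)$-amplification proof}, $\Con_f$ is a Boolean function on $\ell'$ bits, and $\Red$ must recover $f$ from every $D$ that agrees with $\Con_f$ on at least a $\half+\eps$ fraction of the inputs.

In both cases $q$ denotes the maximal number of queries made by $\Red$.
\end{definition}

Shaltiel and Viola proved that black-box constructions of pseudo-entropy generators need long seeds, and that amplification needs $\Omega(1/\eps)$ queries even with long advice. These results obstruct the approaches of \cite{DMOZ22} and \cite{CT}, respectively. They left open whether any black-box PRG proof achieves
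\begin{equation}\label{eq:target}
r=(1+o(1))\ell,\qquad m=2^{(1-o(1))\ell},\qquad a=m^{1+o(1)},\qquad q=m^{o(1)},
\end{equation}
and asked whether $q\ge m$ might always be necessary.

\subsection{Our Results}

Table~\ref{tab} compares our results with previous work.

\begin{table}[ht]
\centering\small
\caption{Fast derandomization (top) and black-box amplification (bottom).}\label{tab}
\smallskip
\begin{tabular}{|l|l|l|}
\hline\hline
Result & Hardness against & Additional assumption\\ \hline
\cite{DMOZ22} & randomized nondeterministic circuits & none\\
\cite{CT,DHIP} & deterministic circuits & one-way functions\\
Corollary~\ref{cor:main} & deterministic circuits & none\\ \hline\hline
Result & Advice & Number of queries\\ \hline
\cite{GSV} & $a\le 2^{\gamma\ell}$, for a small constant $\gamma$ & $\Omega(\ell/\eps^2)$\\
\cite{SV22} & $a\le 2^\ell/10$ & $\Omega(1/\eps+\log(2^\ell/a))$\\
Theorem~\ref{thm:amp} & $a\le 2^\ell/10$ & $\Omega(\log(2^\ell/a)/\eps^2)$\\ \hline\hline
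\end{tabular}
\end{table}

\subsubsection{A black-box PRG proof for the extreme high-end}

\begin{theorem}[Main theorem]\label{thm:main}
There is a constant $C$ for which the following holds. Let $\ell$ be sufficiently large, let $\theta\ge\log\ell$ be an integer, and suppose that $\Delta=C\lceil\sqrt{\ell\theta}\rceil$ is smaller than $\ell$. Then there is a black-box $2^{-\theta}$-PRG proof $(\Con,\Red)$ with
\[ r\le\ell+\Delta,\qquad m=2^{\ell-\Delta},\qquad a\le 2^{\ell-\theta},\qquad q\le 2^{\Delta}. \]
Moreover:
\begin{itemize}[noitemsep]
\item If $D$ is a circuit of size $m$, then for every $\alpha$, $\Red^D(\cdot,\alpha)$ has a circuit of size $2^{\ell-\theta}$.
\item Given $\theta$, the truth table of $f$ and a seed $y$, one can compute $\Con_f(y)$ in time $2^{\ell+\Delta}$.
\end{itemize}
\end{theorem}

Taking $\theta=\lceil\log\ell\rceil$ achieves \eqref{eq:target}, with $q=2^{O(\sqrt{\ell\log\ell})}$. Since both $\Con$ and $\Red$ are efficient, the theorem also settles the main open problem of \cite{SV22}.

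\begin{corollary}\label{cor:main}
\textsc{The extreme high-end hardness assumption} implies that extreme high-end PRGs exist.

More generally, let $\gamma>0$ be a small constant or a function tending to zero. Suppose that for all large $\ell$, the truth table of $f_\ell$ is computable in time $2^{(2+\gamma)\ell}$ and $f_\ell$ has no circuit of size $2^{(1-\gamma)\ell}$. Then there is a $\frac1{10}$-PRG with seed length $(1+O(\sqrt\gamma)+o(1))\log m$, all of whose outputs can be listed in time $m^{2+O(\sqrt\gamma)+o(1)}$.
\end{corollary}

\paragraph{The assumption is necessary.}
Given an extreme high-end PRG, the indicator of the $(r+1)$-bit prefixes of its outputs is a hard function \cite{ISW}. It satisfies the hypothesis of the second part of Corollary~\ref{cor:main} with $\gamma=o(1)$. So that hypothesis is \emph{equivalent} to the existence of extreme high-end PRGs.

\paragraph{Comparison with constructions from one-way functions.}
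Our generator takes nearly linear time per seed once the truth table of $f$ has been computed. The generator of \cite{DHIP} needs no such preprocessing, and its exponents have $O(\gamma)$ where ours have $O(\sqrt\gamma)$. We do not match it in these two respects.

\paragraph{Technique.}
Following \cite{CT}, we compose an inner generator that has a short seed with an outer generator that stretches $m^{o(1)}$ bits to $m$ bits and has circuits of size $m^{1+o(1)}$. Chen and Tell use one-way functions for the outer generator. We build it from the following map: given a table $g$, choose $m$ random tuples of $c=m^{o(1)}$ positions, and output the parity of $g$ on each tuple.

Suppose that a test which sees the tuples can tell these parities from uniform bits. To learn a bit $g(z)$, our reduction prepares random tuples together with the vector
\[ (\text{true parities})\ \oplus\ g(z)\cdot s, \]
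where $s$ is uniform and independent of the tuples. This vector is correct if $g(z)=0$, and is completely uniform if $g(z)=1$. So the test reveals $g(z)$, and there is no loss of a factor $m$.

The difficulty is to prepare such a vector for every $z$, from advice much shorter than $g$. We use a code of rate close to one in which every coordinate has many disjoint repair sets. The short syndrome of a word determines its parity on each repair set of $x$, up to adding the single bit at $x$. Depending on $s_i$, the $i$th tuple is either such a repair set or a tuple whose parity is stored in the advice. We embed the coordinates of the code into the table at random, which makes the two cases look identical.

The tuples take more bits to describe than the parities they produce. To obtain stretch, we apply the same tuples to $m^{o(1)}$ different parts of the truth table, and iterate. A hybrid argument is used here, but it has only $m^{o(1)}$ steps.

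\paragraph{Origins of the ingredients.}
Reductions in which a guess yields either the real or the uniform distribution go back to Impagliazzo and Naor \cite{IN}. Search-to-decision reductions for sparse parities and local functions appear in \cite{App,BSV}, where the reduction has no advice about the table. Hiding the queries of a local decoder by a secret relabeling is the idea behind the private information retrieval schemes of \cite{BIPW,CHR}. Our way of hiding $s$ was also suggested by conditional disclosure of secrets, as in \cite{LVW}. The codes are the multiplicity codes of \cite{KSY}, whose disjoint repair sets were studied in \cite{AY}. Sampling blocks and reusing a seed across them follows \cite{NZ}. The new step is the compression argument above (Lemma~\ref{lem:xor}), together with its use in a PRG.

\subsubsection{A stronger lower bound for hardness amplification}

Our generator avoids amplifying hardness to $\half+1/m$. The next theorem shows that such amplification costs even more than was proved in \cite{SV22}.

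\begin{theorem}\label{thm:amp}
Let $\ell$ be sufficiently large, $0<\eps\le\frac1{10}$ and $a\le 2^\ell/10$. Every black-box $(\half+\eps)$-amplification proof with advice length $a$ has
\[ q=\Omega\left(\frac{1}{\eps^2}\cdot\log\frac{2^\ell}{a+1}\right). \]
\end{theorem}

For short advice this recovers the bound of Grinberg, Shaltiel and Viola \cite{GSV}. In the extreme high-end it is tight unless $\eps$ is very small, as explained in Section~\ref{sec:amp}.

\paragraph{Technique.}
As in \cite{SV10,GSV,RSV,SV22}, we compare a noisy copy of $\Con_f$ with a uniform oracle. We do not convert the reduction into a constant-depth circuit, as \cite{RSV,SV22} do. Instead we run it on a sequence of random inputs. The sequence is short enough that the answers reveal little about $f$, so each run has a noticeable chance of erring. The advice cannot compensate for all of these chances.

\subsection{Organization of this paper}
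Section~\ref{sec:prelim} fixes notation and states the results that we cite. Section~\ref{sec:prg} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:main}. Section~\ref{sec:amp} proves Theorem~\ref{thm:amp}, and Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Tables and decoders.}
Logarithms are in base two, $k=2^\ell$, and $\Ot(X)$ stands for $X\cdot\poly(\ell)$. We identify a Boolean function with its truth table. The size of a circuit counts its inputs and its wires, including the wires that enter oracle gates. A \textsf{decoder} for tables of length $L$ is an oracle circuit $\Dec(z,\alpha)$, where $z$ is a position in the table and $\alpha$ is the advice. In particular, its size bounds its advice length.

\paragraph{Lookups.}
Suppose that a circuit is given an array and a list of addresses. It can output the addressed entries in size $\Ot(n)$, where $n\le 2^{O(\ell)}$ is the total length of its input and output. To do so, it sorts the entries and the requests together using Batcher's network \cite{Bat}, copies each entry to the requests that follow it, and sorts back. The same procedure runs in uniform time $\Ot(n)$.

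\paragraph{The Impagliazzo--Wigderson generator.}
We use the relativizing form of \cite{IW}, due to Klivans and van Melkebeek.

\begin{theorem}[\cite{IW,KvM}]\label{thm:IW}
There are an integer constant $\kappa\ge2$ and a polynomial-time map $(g,y)\mapsto\IW_g(y)$ with the following property. If $M$ is a large power of two and $g$ is a table of length $M^\kappa$, then $\IW_g:\B^{O(\log M)}\to\B^M$. For every $B:\B^M\to\B$ with $\adv_B(\IW_g(U),U_M)\ge1/M$, the function $g$ has a $B$-oracle circuit of size at most $M^{\kappa/2}$.
\end{theorem}

\paragraph{Hasse derivatives.}
For a polynomial $A\in\F_Q[X_1,\dots,X_h]$, the derivatives $A^{(e)}$, $e\in\mathbb{N}^h$, are defined by $A(X+Z)=\sum_e A^{(e)}(X)Z^e$. Let $|e|=\sum_i e_i$. The multiplicity of $A$ at a point $p$ is the least $|e|$ for which $A^{(e)}(p)\ne0$.

\begin{theorem}[\cite{DKSS}]\label{thm:mult}
The multiplicities of a nonzero polynomial $A$ at the points of $\F_Q^h$ sum to at most $\deg(A)\cdot Q^{h-1}$.
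\end{theorem}

\section{A black-box PRG proof for the extreme high-end}\label{sec:prg}

\subsection{A more general statement}

Fix a large $\ell$ and an integer $\theta$ with $\log\ell\le\theta\le\ell$. Set
\[ \lambda=2^\theta,\qquad W=2^{\lceil\sqrt{\ell\theta}\rceil},\qquad\text{so that}\quad \ell\le\lambda\le W. \]
The reduction will compress $f$ by a factor of about $\lambda$. All other losses will be powers of $W$.

\begin{theorem}\label{thm:general}
There is a constant $C_1$ such that for every power of two $m$ with $2\le m\le k/W^{3C_1}$, there is a black-box $\frac1\lambda$-PRG proof with output length $m$ and seed length $\ell+O(\log W)$. The reduction is a decoder of size $\Ot(k/\lambda)$ with $W^{O(1)}$ oracle gates. Given the truth table of $f$, the map $\Con_f$ is computable in time $kW^{O(1)}$.
\end{theorem}

\paragraph{Theorem~\ref{thm:main} follows from Theorem~\ref{thm:general}.}
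Apply Theorem~\ref{thm:general} with a large constant multiple of $\theta$ in place of $\theta$. As $2^\theta\ge\ell$, the reduction then has size at most $2^{\ell-\theta-1}$, while $\log W=O(\sqrt{\ell\theta})$. For large enough $C$, the choice $m=2^{\ell-\Delta}$ is allowed, the bounds on seed length and time hold, and $q\le2^{\Delta-\theta-1}$. Replacing the oracle gates by circuits of size $m$ adds at most $qm\le2^{\ell-\theta-1}$ to the size.

\paragraph{Corollary~\ref{cor:main} follows from Theorem~\ref{thm:main}.}
Let $\theta=\lceil\max(\gamma\ell,\log\ell)\rceil$, so that $\Delta=(O(\sqrt\gamma)+o(1))\ell$. Given $m$, take the least large enough $\ell$ with $\ell-\Delta\ge\log m$, and truncate $\Con_{f_\ell}$ to $m$ bits. A distinguisher of size $m$ would give a circuit of size $2^{\ell-\theta}\le2^{(1-\gamma)\ell}$ for $f_\ell$. Computing the truth table once and then all outputs takes time $2^{(2+\gamma)\ell}+2^{2\ell+2\Delta}$. Finally, \textsc{the extreme high-end hardness assumption} gives the hypothesis with $\gamma=o(1)$.

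\paragraph{Parameters.}
The rest of this section proves Theorem~\ref{thm:general}. Let
\[ c=W^{28},\qquad \delta=\frac1{16\lambda c\ell^2},\qquad R=\frac{4\ell}{\delta^2}. \]
Let $\F$ be the smallest field of characteristic two with $|\F|\ge4\ell\lambda/\delta$, and let $d=|\F|^2$. The quantities $c$, $1/\delta$, $R$ and $d$ are all $W^{O(1)}$. We use two intermediate table lengths,
\[ K=k/W^{C_1},\qquad N=2^\nu=k/W^{2C_1}. \]
None of the exponents hidden in $W^{O(1)}$ or $\Ot(\cdot)$ below depends on $C_1$. We may therefore choose $C_1$ last, so that each of the ratios $k/K$, $K/N$ and $N/m$ exceeds every factor $W^{O(1)}$ that occurs in the proof.

\subsection{Two lemmas on decoders}

\paragraph{Sparse parities.}
Let $g$ be a table of length $N$, and let $P=(p_{i,j})$ be an array of positions in $\B^\nu$ with $c$ columns. Define the string $\XOR_g(P)$, which has one bit for each row, by
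\[ \XOR_g(P)_i=\bigoplus_{j=1}^c g(p_{i,j}). \]

\begin{lemma}[Distinguishing parities implies compression]\label{lem:xor}
There is a decoder for tables of length $N$, with advice length $\Ot(N/\lambda)$, size $NW^{O(1)}$ and $R$ oracle gates, that recovers $g$ from every $B$ satisfying
\[ \adv_B\big((P,\XOR_g(P)),\,(P,U_m)\big)\ge\delta. \]
Here $P$ is a uniformly random array with $m$ rows.
\end{lemma}

\paragraph{Subtables.}
The second lemma passes from parts of a table to the whole table. Let $L,L'$ be powers of two with $d\lambda\le L'\le L\le k$. Cut a table $f$ of length $L$ into $J=dL/L'$ \emph{pieces} of length $L'/d$, indexed by $\B^{\log J}$. Note that $\log d\le\log J\le\ell$.

For $(\xi,\eta)\in\F^2$, let $\tau_{\xi,\eta}$ be the first $\log J$ bits of $(\eta,\eta\xi,\dots,\eta\xi^{\ell-1})$, written in a fixed basis of $\F$ over $\F_2$. This is a small-bias set in the style of \cite{AGHP}. For $v\in\B^{\log J}$, the \textsf{subtable} $f[v]$ of length $L'$ is the concatenation of the $d$ pieces with indices $v\oplus\tau_{\xi,\eta}$. It is computable from $f$ and $v$ in time, and circuit size, $\Ot(L)+W^{O(1)}$.

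\begin{lemma}[From subtables to the table]\label{lem:cover}
Let $\Dec$ be a decoder for tables of length $L'$, with size $S$ and advice length $\Ot(L'/\lambda)$. There is a decoder $\Dec'$ for tables of length $L$, with size $S+\Ot(L/\lambda)$, advice length $\Ot(L/\lambda)$ and the same number of oracle gates, such that the following holds for all $f$ and $B$. If $\Dec$ recovers $f[v]$ from $B$ for at least a $\delta$ fraction of the strings $v$, then $\Dec'$ recovers $f$ from $B$.
\end{lemma}

The lemmas are proved in Sections~\ref{sec:xor} and~\ref{sec:cover}. We first use them to construct the generator.

\subsection{The outer generator}

Let $F$ be a table of length $K$, and set $w=2c\nu$ and $T=\log m$. A seed of the generator $\Out_F$ consists of:
\begin{itemize}[noitemsep]
\item A string $z_0$ of length $c\nu$.
\item For every $t\in[T]$ and $b\in[w]$, the index $v_{t,b}$ of a subtable $g_{t,b}=F[v_{t,b}]$ of length $N$.
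\end{itemize}
For $t=1,\dots,T$, \emph{level} $t$ reads $z_{t-1}\in\B^{2^{t-1}c\nu}$ as an array of positions with $2^{t-1}$ rows, and computes
\[ z_t=\big(\XOR_{g_{t,1}}(z_{t-1}),\dots,\XOR_{g_{t,w}}(z_{t-1})\big). \]
This string has length $w2^{t-1}=2^tc\nu$, as the next level requires. The output is the first $m$ bits of $z_T$.

The seed length is at most $c\nu+wT\ell=W^{O(1)}$. By batched lookups, the levels can be evaluated from the tables $g_{t,b}$ in time and circuit size $NW^{O(1)}$. Hence $\Out_F$ can be evaluated from $F$ and the seed in time and circuit size $KW^{O(1)}$.

\begin{lemma}\label{lem:outer}
There is a decoder for tables of length $K$, with size $\Ot(K/\lambda)$ and $R$ oracle gates, that recovers $F$ from every $D$ with $\adv_D(\Out_F(U),U_m)\ge\frac1{4\lambda}$.
\end{lemma}

\begin{proof}
For $t\in[T]$ and $0\le b\le w$, define a distribution $H_{t,b}$ as follows. Choose all the subtable indices, and the string $z_{t-1}$, uniformly. Compute the first $b$ blocks of $z_t$ as in the generator, and choose its other $w-b$ blocks uniformly. Then apply the remaining levels and output $m$ bits.

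We have $H_{1,w}=\Out_F(U)$, $H_{T,0}=U_m$, and $H_{t,0}=H_{t+1,w}$ for $t<T$. As $wT\le2c\ell^2$, there are $t$ and $b\ge1$ with
\[ \adv_D(H_{t,b},H_{t,b-1})\ge\frac1{4\lambda wT}\ge2\delta. \]
By averaging, we can fix all indices other than $v=v_{t,b}$, and fix blocks $b+1,\dots,w$ of $z_t$, while keeping this advantage.

Define a test $B(P,u)$, where $P$ has $m$ rows and $u\in\B^m$. It keeps the first $2^{t-1}$ rows $P'$ of $P$ and the first $2^{t-1}$ bits $u'$ of $u$. It sets
\[ z_t=\big(\XOR_{g_{t,1}}(P'),\dots,\XOR_{g_{t,b-1}}(P'),\,u',\,\text{the fixed blocks}\big), \]
applies the remaining levels, and runs $D$ on the result. The test $B$ does not depend on $v$. On average over $v$, it distinguishes $(P,\XOR_{F[v]}(P))$ from $(P,U_m)$ with advantage at least $2\delta$. So its advantage is at least $\delta$ for at least a $\delta$ fraction of the strings $v$.

For each such $v$, the decoder of Lemma~\ref{lem:xor} recovers $F[v]$ from $B$. By Lemma~\ref{lem:cover}, a decoder of size $\Ot(K/\lambda)+NW^{O(1)}$ with $R$ oracle gates recovers $F$ from $B$.

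It remains to implement $B$. Add to the advice the pair $(t,b)$, the fixed blocks, and the fewer than $wT$ fixed tables. This takes $NW^{O(1)}$ bits. A single circuit of size $NW^{O(1)}$ prepares the input to $D$ for each of the $wT$ possible pairs $(t,b)$, selects the correct one, and makes one query. Substituting it for each oracle gate gives total size $\Ot(K/\lambda)+NW^{O(1)}$. This is $\Ot(K/\lambda)$ by the choice of $C_1$.
\end{proof}

\subsection{The inner generator and the proof of Theorem~\ref{thm:general}}

Let $M=W^{O(1)}$ be the least power of two that is at least $d\lambda$, $1/\delta$ and $c\nu+wT\ell$. For a table $f$ of length $k$, consider its subtables of length $M^\kappa$, and define
\[ \In_f(v,y)=\IW_{f[v]}(y)\in\B^M. \]
This generator has seed length at most $\ell+O(\log W)$, and is computable from $f$ in time $\Ot(k)+W^{O(1)}$.

\begin{lemma}\label{lem:inner}
There is a decoder for tables of length $k$, with size $\Ot(k/\lambda)$ and $W^{O(1)}$ oracle gates, that recovers $f$ from every $B$ with $\adv_B(\In_f(U),U_M)\ge2\delta$.
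\end{lemma}

\begin{proof}
For at least a $\delta$ fraction of the strings $v$, the test $B$ has advantage at least $\delta\ge1/M$ against $\IW_{f[v]}$. By Theorem~\ref{thm:IW}, each such $f[v]$ has a $B$-oracle circuit of size $M^{\kappa/2}$. Its description has length $\Ot(M^{\kappa/2})\le\Ot(M^\kappa/\lambda)$. A universal circuit that evaluates such descriptions is a decoder of size $W^{O(1)}$. Apply Lemma~\ref{lem:cover} to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $v_0$ be the index of a subtable of $f$ of length $K$, and define
\[ \Con_f(v_0,v,y)=\Out_{f[v_0]}\big(\In_f(v,y)\big), \]
where $\Out$ ignores any surplus seed bits. The index $v_0$ has length $\log(dk/K)=C_1\log W+\log d$. So the seed length is $\ell+O(\log W)$, and the running time is $kW^{O(1)}$.

Suppose that $\adv_D(\Con_f(U),U_m)>1/\lambda$. Let $H$ be the distribution $\Out_{f[v_0]}(U_M)$ for a uniform $v_0$. One of the following cases holds.

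\emph{Case 1: $\adv_D(\Con_f(U),H)\ge\frac1{2\lambda}$.} For some fixed $v_0$, the test $B=D\circ\Out_{f[v_0]}$ has advantage at least $\frac1{2\lambda}\ge2\delta$ against $\In_f$. Lemma~\ref{lem:inner} recovers $f$ from $B$. We add the $K$ bits of $f[v_0]$ to the advice, and implement each query to $B$ in size $KW^{O(1)}$ with one query to $D$. The total size is $\Ot(k/\lambda)+KW^{O(1)}=\Ot(k/\lambda)$.

\emph{Case 2: $\adv_D(H,U_m)\ge\frac1{2\lambda}$.} For at least a $\frac1{4\lambda}\ge\delta$ fraction of the strings $v_0$, the test $D$ has advantage at least $\frac1{4\lambda}$ against $\Out_{f[v_0]}$. For these strings, Lemma~\ref{lem:outer} recovers $f[v_0]$ from $D$. Lemma~\ref{lem:cover} then recovers $f$ from $D$, in size $\Ot(k/\lambda)$.

Neither decoder depends on $f$ or $D$, and each has $W^{O(1)}$ oracle gates. The reduction contains both, and one more advice bit selects between them.
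\end{proof}

\subsection{Proof of Lemma~\ref{lem:xor}}\label{sec:xor}

We need a code of high rate with many disjoint repair sets. The next lemma is proved in Section~\ref{sec:code}.

\begin{lemma}\label{lem:code}
For every $1\le n\le k$ there are a set $Y$ with $n\le|Y|\le cn$, and a linear code $\Code\subseteq\F_2^Y$ of codimension at most $|Y|/\lambda$, with the following property. Every $x\in Y$ has pairwise disjoint sets $S_{x,1},\dots,S_{x,n}\subseteq Y\setminus\{x\}$, each of size at most $c$, such that
\[ \phi(x)=\sum_{y\in S_{x,i}}\phi(y)\qquad\text{for all $\phi\in\Code$ and $i\in[n]$}. \]
A circuit of size $nW^{O(1)}$ lists these sets when given $x$.
\end{lemma}

Apply the lemma with $n=Rm$. Let $I\subseteq Y$ be the complement of an information set of $\Code$. Then $|I|\le|Y|/\lambda$, and every word in $\F_2^Y$ is congruent modulo $\Code$ to a word supported on $I$.

Let $Y^+$ be the disjoint union of $Y$ and the set $[n]\times[c]$ of \emph{dummy} points. By the choice of $C_1$, we have $|Y^+|\le2cRm\le N/\lambda$. Choose an integer $\beta$ with
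\[ \ell N/|Y|\le2^\beta<2\ell N/|Y|. \]
Since $4\ell\le R\le|Y|\le N$, we have $0\le\beta\le\nu$. The set of \emph{offsets} is the subspace $\mathcal O=\B^\beta\times\{0\}^{\nu-\beta}$.

\paragraph{The advice.}
Let $\pi:Y^+\to\B^\nu$ and $s\in\B^n$, to be chosen later. For each offset $o$, define a word $g_o\in\F_2^Y$ by
\[ g_o(y)=g(\pi(y)\oplus o). \]
Let $\tilde g_o$ be a word supported on $I$ with $g_o+\tilde g_o\in\Code$. The advice contains:
\begin{itemize}[noitemsep]
\item The map $\pi$, the string $s$, and the bit $g(\pi(y))$ for every $y\in Y^+$.
\item The restriction of $\tilde g_o$ to $I$, for every $o\in\mathcal O$.
\item A threshold and a bit, specified at the end of the proof.
\end{itemize}
The first item takes $\Ot(N/\lambda)$ bits. The second takes $2^\beta|I|\le2\ell N/\lambda$ bits.

\paragraph{The queries.}
For each pair $(x,o)\in Y\times\mathcal O$ we define $R$ queries. For $i\in[n]$, let $y_{i,1},\dots,y_{i,c}$ list the elements of $S_{x,i}$, with each unused slot $j$ filled by the dummy point $(i,j)$. These $nc$ points are distinct, and none of them is $x$. Define positions
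\[ p_{i,j}=\begin{cases}\pi(y_{i,j})\oplus o&\text{if $s_i=1$ and $y_{i,j}\in Y$,}\\ \pi(y_{i,j})&\text{otherwise,}\end{cases} \]
and bits (with sums taken modulo two)
\[ u_i=\begin{cases}\displaystyle\sum_{j=1}^c g(\pi(y_{i,j}))&\text{if $s_i=0$,}\\[3ex]
\displaystyle\tilde g_o(x)+\sum_{y\in S_{x,i}}\tilde g_o(y)+\sum_{j:\,y_{i,j}\notin Y}g(\pi(y_{i,j}))&\text{if $s_i=1$.}\end{cases} \]
All of these can be computed from $x$, $o$ and the advice. Split the $n$ rows of $P=(p_{i,j})$, and the corresponding bits $u_i$, into $R$ groups of $m$. Each group is one query to $B$.

\begin{claim}\label{clm:identity}
For every $i\in[n]$, $\;u_i=\XOR_g(P)_i+s_i\cdot g(\pi(x)\oplus o)$.
\end{claim}

\begin{proof}
This is immediate if $s_i=0$. If $s_i=1$, apply the repair identity to the codeword $g_o+\tilde g_o$. It gives
\[ \tilde g_o(x)+\sum_{y\in S_{x,i}}\tilde g_o(y)=g_o(x)+\sum_{y\in S_{x,i}}g_o(y). \]
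The last sum is the parity of $g$ on the positions of row $i$ that come from points of $Y$. Adding the dummy terms proves the claim.
\end{proof}

Let $\mathcal D_0$ be the distribution of a uniform $m$-row array together with its parities under $g$. Let $\mathcal D_1$ be the distribution of such an array together with $m$ independent uniform bits. Let $\mu_0,\mu_1$ be the probabilities that $B$ accepts them, so that $|\mu_0-\mu_1|\ge\delta$.

\begin{claim}\label{clm:iid}
Fix $(x,o)$, and choose $\pi$ and $s$ uniformly and independently. Conditioned on any value of $\pi(x)$, the $R$ queries are independent samples from $\mathcal D_b$, where $b=g(\pi(x)\oplus o)$.
\end{claim}

\begin{proof}
The values $\pi(y_{i,j})$ are uniform, mutually independent, and independent of $\pi(x)$ and $s$. For each fixed $s$, the array $P$ is a fixed translate of these values, and is therefore uniform. Thus $P$ and $s$ are uniform and independent. By Claim~\ref{clm:identity}, $u=\XOR_g(P)$ if $b=0$, and $u=\XOR_g(P)\oplus s$ if $b=1$. In the second case $u$ is uniform and independent of $P$.
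\end{proof}

\begin{claim}\label{clm:good}
There are $\pi$ and $s$ such that:
\begin{enumerate}[noitemsep]
\item Every $z\in\B^\nu$ equals $\pi(x)\oplus o$ for some $(x,o)\in Y\times\mathcal O$.
\item For every $(x,o)$, the fraction of its queries that $B$ accepts differs from $\mu_{g(\pi(x)\oplus o)}$ by less than $\delta/2$.
\end{enumerate}
\end{claim}

\begin{proof}
Choose $\pi$ and $s$ uniformly. A given coset of $\mathcal O$ is disjoint from $\pi(Y)$ with probability $(1-2^\beta/N)^{|Y|}\le e^{-\ell}$. So the first item fails with probability at most $2^\ell e^{-\ell}<\half$.

By Claim~\ref{clm:iid} and Hoeffding's inequality, the second item fails for a given pair with probability at most $2e^{-R\delta^2/2}=2e^{-2\ell}$. There are fewer than $2\ell N\le2^{2\ell}$ pairs, so it fails for some pair with probability less than $\half$.
\end{proof}

\paragraph{The decoder.}
Use the $\pi$ and $s$ of Claim~\ref{clm:good}. On input $z$, the decoder scans $\pi$ to find a pair $(x,o)$ with $\pi(x)\oplus o=z$. It makes the $R$ queries of this pair, and counts how many are accepted. The count is strictly closer to $R\mu_{g(z)}$ than to $R\mu_{1-g(z)}$. So the decoder can determine $g(z)$ from the threshold $\lfloor R(\mu_0+\mu_1)/2\rfloor$ and a bit saying which of $\mu_0,\mu_1$ is larger.

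Listing the repair sets takes size $nW^{O(1)}$. The scan, the lookups and the sums take size $\Ot(N+nc)$. The total is $NW^{O(1)}$, which proves Lemma~\ref{lem:xor}. \qed

\subsubsection{Proof of Lemma~\ref{lem:code}}\label{sec:code}

We use a multiplicity code \cite{KSY} and include its analysis for our parameters. Let $h=\lceil\sqrt{\ell/\theta}\rceil+1$. Let $\sigma$ be the power of two in $[2h^2\lambda,4h^2\lambda)$, and set
\[ Q=\sigma\cdot2^{\lceil(\log n)/(h-1)\rceil},\qquad E=\{e\in\mathbb N^h:|e|<\sigma\},\qquad Y=\F_Q^h\times E\times[\log Q]. \]
For each polynomial $A$ over $\F_Q$ in $h$ variables with total degree less than $\sigma(Q-1)$, the code $\Code$ has a codeword that lists the bits of $A^{(e)}(p)$, for all $p\in\F_Q^h$ and $e\in E$. Bits are taken in a fixed basis of $\F_Q$ over $\F_2$.

\paragraph{Rate.}
By Theorem~\ref{thm:mult}, a nonzero such polynomial cannot have multiplicity at least $\sigma$ at every point. So the encoding is injective. Using $|E|=\binom{\sigma+h-1}{h}$ and $Q\ge\sigma$, its rate is
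\[ \prod_{j=0}^{h-1}\frac{\sigma(Q-1)+j}{Q(\sigma+j)}\ \ge\ \Big(1-\frac1Q-\frac h\sigma\Big)^h\ \ge\ 1-\frac{2h^2}\sigma\ \ge\ 1-\frac1\lambda. \]

\paragraph{Repair sets.}
Consider first a coordinate $x$ located at the point $p=0$. For a direction $b\in\F_Q^h$, let $A_b(Z)=A(Zb)$. Its $j$th Hasse derivative at $t\in\F_Q$ is $\sum_{|e|=j}A^{(e)}(tb)\,b^e$. Hence the symbols at the points $tb$ with $t\ne0$ determine the derivatives of $A_b$ of orders less than $\sigma$ at $Q-1$ points. As $\deg A_b<\sigma(Q-1)$, they determine $A_b$. In particular, for each $j<\sigma$ they determine its $j$th coefficient
\[ \sum_{|e|=j}A^{(e)}(0)\,b^e. \]
Restrict to directions $b=(1,b_2,\dots,b_h)$. The displayed expression is then a polynomial in $b_2,\dots,b_h$ of degree less than $\sigma$, whose coefficients are the values $A^{(e)}(0)$ with $|e|=j$. It is determined by its values on any grid with $\sigma$ values in each variable.

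Partition $\F_Q$ into sets of size $\sigma$. This yields $(Q/\sigma)^{h-1}\ge n$ disjoint grids, and we keep $n$ of them. For each grid, the coordinates on its $\sigma^{h-1}$ punctured lines determine the coordinate $x$. Since $\Code$ is linear over $\F_2$, the coordinate $x$ is the sum of some subset of them. Let $S_{x,i}$ be this subset for the $i$th grid. Punctured lines in different directions are disjoint and avoid the origin, so the sets are disjoint and avoid $x$.

The code is invariant under translations of $\F_Q^h$. For a coordinate located at another point $p$, we translate the corresponding sets by $p$.

\paragraph{Sizes.}
For large $\ell$ we have $h\le3\sqrt{\ell/\theta}$ and $\sigma\le\lambda^3$. It follows that $|E|\le\sigma^h\le W^9$, that $\log Q\le Q\le2\sigma W\le2W^4$, and that $2^{h-1}\le W$. Each repair set has size at most
\[ \sigma^{h-1}Q\,|E|\log Q\le4W^{26}\le c, \]
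and
\[ n\le|Y|=(Q/\sigma)^{h-1}\cdot\sigma^{h-1}Q\,|E|\log Q\le2^{h-1}n\cdot4W^{26}\le cn. \]
To list the sets, a circuit hardwires those of the $|E|\log Q\le c$ coordinates at the origin, selects the relevant ones, and translates them. This takes size $nW^{O(1)}$. \qed

\subsection{Proof of Lemma~\ref{lem:cover}}\label{sec:cover}

Call $v$ \emph{good} if $\Dec$ recovers $f[v]$ from $B$. We will cover almost all the pieces of $f$ by good subtables, with little overlap.

\begin{claim}\label{clm:cover}
Let $X$ be a set of $\mu J$ piece indices, where $\mu\ge1/\lambda$. Some good subtable contains at least $d\mu/4$ distinct pieces from $X$.
\end{claim}

\begin{proof}
The value of a nontrivial character of $\B^{\log J}$ at $\tau_{\xi,\eta}$ has the form $(-1)^{\operatorname{Tr}(\eta A(\xi))}$, for a nonzero polynomial $A$ of degree less than $\ell$. Its average over $(\xi,\eta)$ is $\Pr[A(\xi)=0]\le\ell/|\F|\le\delta/(4\lambda)$.

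Let $\psi(v)=\Pr_{\xi,\eta}[v\oplus\tau_{\xi,\eta}\in X]$. For uniform $v$, the mean of $\psi(v)$ is $\mu$. By Parseval's identity, its variance is at most $\mu(\delta/4\lambda)^2$. Chebyshev's inequality gives
\[ \Pr_v[\psi(v)<\mu/2]\le\frac4\mu\Big(\frac{\delta}{4\lambda}\Big)^2<\delta. \]
So some good $v$ has $\psi(v)\ge\mu/2$. The pairs with $\eta=0$ form a fraction $1/|\F|\le\mu/4$ of all pairs. The other pairs give distinct shifts, because $\tau_{\xi,\eta}$ begins with $(\eta,\eta\xi)$. The claim follows.
\end{proof}

Choose good subtables one at a time, applying Claim~\ref{clm:cover} to the set of pieces not yet covered. Each step multiplies the size of this set by at most $1-d/(4J)=1-L'/(4L)$. After at most $4\theta L/L'$ steps, at most $J/\lambda$ pieces remain. The advice of $\Dec'$ consists of:
\begin{itemize}[noitemsep]
\item The advice of $\Dec$ for each chosen subtable. This takes $(4\theta L/L')\cdot\Ot(L'/\lambda)=\Ot(L/\lambda)$ bits.
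\item The contents of the remaining pieces. This takes at most $L/\lambda$ bits.
\item For each piece, a pointer either to its stored contents or to its location in a chosen subtable. This takes $O(\ell J)$ bits, and $J=dL/L'\le L/\lambda$.
\end{itemize}
On input $z$, the decoder follows the pointer of the piece containing $z$. It either reads the stored bit, or retrieves the advice of the subtable and runs $\Dec$ once. The lookups add $\Ot(L/\lambda)$ to the size. \qed

\section{A stronger lower bound for hardness amplification}\label{sec:amp}

In this section we prove Theorem~\ref{thm:amp}. Choose a uniform table $F$ of length $k$, and consider two experiments. In the \emph{noisy} experiment $\mathcal N$, each entry of the oracle independently agrees with $\Con_F$ with probability $\half+\eps$. In the \emph{uniform} experiment $\mathcal U$, the oracle is uniform and independent of $F$.

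\begin{lemma}\label{lem:change}
Consider an adaptive algorithm that makes at most $t$ queries. Let $E$ be an event determined by $F$, the coins of the algorithm, and the answers it receives. Then
\[ \Pr_{\mathcal N}[E]^2\le e^{5\eps^2t}\Pr_{\mathcal U}[E]\qquad\text{and}\qquad\Pr_{\mathcal U}[E]^2\le e^{5\eps^2t}\Pr_{\mathcal N}[E]. \]
The same holds if $F$ and some oracle entries are fixed to the same values in both experiments.
\end{lemma}

\begin{proof}
Fix $F$ and the coins. A query to a new entry multiplies the second moment of the likelihood ratio $\mathcal N/\mathcal U$, taken under $\mathcal U$, by $1+4\eps^2$. It multiplies the second moment of $\mathcal U/\mathcal N$, taken under $\mathcal N$, by $(1-4\eps^2)^{-1}$. Both factors are at most $e^{5\eps^2}$, as $\eps\le\frac1{10}$. Average over $F$ and the coins, and apply the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:amp}}

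Greenberg and Mohri \cite{GM} showed that a binomial variable with parameters $n$ and $p>1/n$ is at least its mean with probability greater than $\frac14$. So with probability at least $\frac14$, the noisy oracle agrees with $\Con_F$ on at least a $\half+\eps$ fraction of the inputs. (This is trivial if $\Con_F$ has only one entry.)

Put $b=a+2$. By averaging, there is an advice string $\alpha$ for which the event
\[ A=\{\Red(x,\alpha)\text{ outputs }F(x)\text{ for all }x\} \]
has $\Pr_{\mathcal N}[A]\ge2^{-b}$. Fix this $\alpha$, and write $\rho=\eps^2q$. Our goal is to show that $\rho=\Omega(\log(k/(a+1)))$.

\begin{claim}\label{clm:first}
$\rho\ge1/15$.
\end{claim}

\begin{proof}
Running the reduction on all inputs takes at most $kq$ queries, and $\Pr_{\mathcal U}[A]=2^{-k}$. Lemma~\ref{lem:change} gives $2^{-2b}\le e^{5\rho k}2^{-k}$. As $b\le k/4$, we get $5\rho\ge(\ln2)/2$.
\end{proof}

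Let $n=\lfloor k/(100\rho)\rfloor$, which is at most $k$. If $b>k/100$ then Claim~\ref{clm:first} proves the theorem, and if $n=0$ then $\rho>k/100$. So assume that $b\le k/100$ and $n\ge1$.

Run the reduction on independent uniform inputs $x_1,\dots,x_n$. Let $h_i$ be the history of the first $i$ runs, consisting of their inputs, queries and answers. For a history $h$, let $g_h(x)$ be a most likely output of $\Red(x,\alpha)$ when the entries in $h$ keep their values and all other entries are uniform. The table $g_h$ depends only on $h$. Call $h$ \emph{informed} if $g_h$ differs from $F$ in at most $k/4$ positions.

\begin{claim}\label{clm:informed}
Under $\mathcal N$, the probability that some $h_i$ with $i<n$ is informed is at most $2^{-b-1}$.
\end{claim}

\begin{proof}
Under $\mathcal U$ the histories are independent of $F$. By Hoeffding's inequality, the event then has probability at most $ke^{-k/8}$. The runs make at most $nq$ queries, and $5\eps^2nq\le k/20$. By Lemma~\ref{lem:change}, the probability under $\mathcal N$ is at most $(ke^{-k/8+k/20})^{1/2}$. For large $k$, this is at most $e^{-k/40}\le2^{-b-1}$.
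\end{proof}

\begin{claim}\label{clm:err}
Under $\mathcal N$, condition on $F$ and on a history $h_i$ that is not informed. Then run $i+1$ errs with probability at least $p=e^{-5\rho}/16$.
\end{claim}

\begin{proof}
With probability at least $\frac14$ we have $g_{h_i}(x_{i+1})\ne F(x_{i+1})$. For such an input, the run would err with probability at least $\half$ if the unread entries were uniform. Under the conditioning, the unread entries are still independent noisy copies of the entries of $\Con_F$. By Lemma~\ref{lem:change}, the run errs with probability at least $e^{-5\rho}/4$.
\end{proof}

The event $A$ implies that all $n$ runs are correct. By the last two claims,
\[ 2^{-b}\le2^{-b-1}+(1-p)^n, \]
and so $pn\le b+1$. Since $n\ge k/(200\rho)$, this gives
\[ e^{6\rho}\ge\rho\,e^{5\rho}\ge\frac{k}{3200(a+3)}. \]
Together with Claim~\ref{clm:first}, we obtain $\rho=\Omega(\log(k/(a+1)))$. \qed

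\paragraph{Tightness.}
The proof of the XOR lemma through hard-core sets \cite{Imp,KS} gives a reduction that computes $f$ on all but an $\eta$ fraction of the inputs. It makes $O(\log(1/\eta)/\eps^2)$ queries and uses $\poly(\ell/(\eta\eps))$ bits of advice. Take $\eta=(a/10k)^2$. The set of errors can then be described with at most $2\sqrt\eta\,k=a/5$ further bits. This matches Theorem~\ref{thm:amp} when $a=2^{(1-o(1))\ell}$ and $\eps\ge2^{-\gamma\ell}$, for a small constant $\gamma$. In particular, the bound $\Omega(\ell/\eps^2)$ that \cite{SV22} ask about does not hold in this range.

\section{Conclusion and Open Problems}\label{sec:open}

Nearly maximal hardness against deterministic circuits suffices for extreme high-end PRGs, and a black-box proof need not pay for a hybrid argument over all the output bits. The following questions remain.

\begin{itemize}
\item Can the loss $\Delta=O(\sqrt{\ell\theta})$ in Theorem~\ref{thm:main} be reduced to $O(\theta)$? The square root comes from the size of the repair sets in Lemma~\ref{lem:code}.
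\item Our reduction compresses a table only by a small power of its length. Does hardness $s=2^{\gamma\ell}$, for an arbitrary constant $\gamma>0$, give a black-box PRG with seed length $O(\ell)$ that fools circuits of size $s^{1-o(1)}$?
\item Our generator has subpolynomial error when $\theta=o(\ell)$. What is the best tradeoff between error and output length when the error is polynomially small?
\end{itemize}

\end{document}
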